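\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\M}{\mathbf M}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Algebraic Realization of Area-minimizing Singularities]{On Algebraic Realization of Singularities of Homologically Area-minimizing Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every regular area-minimizing cone, of any dimension and codimension, is a tangent cone of a homologically area-minimizing cycle in a compact nonsingular real algebraic subset of a Euclidean space, with the induced metric. More generally, a unique minimizer with conical singularities survives, with its tangent cones, on finite codimensional families of metrics arbitrarily close to the given one, and these families contain real analytic metrics. No calibration, strict stability or strict minimality is assumed.
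\end{abstract}

\keywords{Area-minimizing cone, realization problem, real analytic metric, conical singularity, finite codimension}
\subjclass{Primary 49Q15, Secondary 53C42, 14P05}
\maketitle

\section{Introduction}

Fix integers $2\le k<N$. Chains and cycles are rectifiable, with coefficients in $G=\Z$ or $G=\Z_2$ (see \cite{FF,Fl}). A $k$-dimensional cone $C\subset\R^N$ is \emph{regular} if it is the multiplicity one cone over a closed embedded submanifold $L$ of the unit sphere. The link $L$ may be disconnected, and it is oriented when $G=\Z$. The cone is \emph{area-minimizing} if no chain with boundary $L$ has less mass than its part in the unit ball. A cycle in a closed Riemannian manifold is a \emph{minimizer} if its mass is least in its homology class.

Tangent cones of minimizers are area-minimizing \cite{F}, and Zhang \cite{Z} asked whether all area-minimizing cones arise in this way. N. Smale \cite{Sm} had realized the strictly stable and strictly minimizing regular hypercones. Zhang realized all regular minimizing hypercones and all oriented Lawlor cones. Recently Liu \cite{L2} realized all regular cones, and cylinders over them, that are area-minimizing modulo $2$.

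In these works the metric is patched together with cut-off functions. The same freedom produces minimizers whose singular set is a Cantor set \cite{L1,Si,L3}, a behavior that is not expected in analytic metrics. A smooth realization therefore leaves the following question open.

\begin{quote}
$(\star)$ \emph{Which area-minimizing cones are tangent cones of minimizers in closed manifolds with real analytic metrics?}
\end{quote}

Complex algebraic cones are, as one sees from their projective closures. We know of no general result.

It does not help to approximate a smooth metric arbitrarily, because this may remove the singularities \cite{Sm2}. If the approximation is subject to finitely many conditions, the perturbation theory begun in \cite{CHS} gives a nearby \emph{minimal} submanifold with the same cones. The difficulty is to show that it still \emph{minimizes}. For hypersurfaces, Hardt and Simon \cite{HS} obtain local minimality when the cone is strictly stable and strictly minimizing. Whether all singular minimizing hypercones have these properties is the subject of Conjectures 1.1 and 1.2 in \cite{Z}. In higher codimension strictness can fail, for instance for two planes meeting at the critical angles. Our results need neither property.

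\begin{thm}\label{real}
Let $C\subset\R^N$ be a $k$-dimensional regular area-minimizing cone other than a plane, and let $X$ be a closed smooth $N$-manifold. Let $\alpha\in H_k(X;G)$ be represented by a connected embedded submanifold. Assume that $\alpha\ne0$, and that $\alpha$ has infinite order if $G=\Z$.

Then $X$ can be embedded in a Euclidean space as a nonsingular real algebraic set so that, for the induced metric, $\alpha$ contains exactly one minimizer. This minimizer has multiplicity one and exactly two singular points, where its tangent cones are isometric to $C$ and $-C$.
\end{thm}

\begin{rem}
One may take $X=T^N$ and $\alpha=[T^k]$, so $(\star)$ is answered for all regular cones. The cylinders $C\times\R^s$ are realized too. Indeed, multiply the minimizer and the ambient manifold by a product of $s$ round circles. Almost every slice of a competitor over this torus lies in $\alpha$, so the coarea inequality shows that the product is a minimizer.
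\end{rem}

Theorem \ref{real} comes from a general approximation theorem. Let $P=\{p_i\}$ be a finite subset of a closed Riemannian manifold $(X,g)$. We say that a cycle $S$ has \emph{conical singularities} at $P$ if the following hold.
\begin{itemize}
\item $\spt S\setminus P$ is a smooth embedded submanifold. Any multiplicities are allowed.
\item In a smooth chart centered at $p_i$, with $g(p_i)$ Euclidean, $\spt S$ is the normal graph over a regular cone of a section $v$ with $|\nabla^jv|=O(|x|^{1+\mu-j})$ for all $j$ and some $\mu\in(0,1]$.
\end{itemize}

\begin{thm}\label{approx}
Let $g$ be a smooth metric on a closed manifold $X$. Suppose that $S$ is the only minimizer in its class and has conical singularities at $P$. Let $\ell\ge1$, and let $\mathcal V$ be a dense linear subspace of the smooth symmetric $2$-tensors on $X$. Then there are metrics $g_\nu\in\mathcal V$ converging to $g$ in $C^\infty$, and $C^\ell$ diffeomorphisms $\Psi_\nu$ converging to the identity in $C^\ell$, such that:
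\begin{enumerate}
\item $\Psi_{\nu\#}S$ is the only minimizer in $[S]$ for $g_\nu$, and it is smooth away from $P$;
\item at each point of $P$, $g_\nu$ has the same $\ell$-jet as $g$, and $\Psi_\nu$ has the same $\ell$-jet as the identity;
\item for some $m$, each $g_\nu$ lies on a $C^1$ submanifold of finite codimension in the space of $C^m$ metrics, every member of which satisfies {\rm(1)} and {\rm(2)} with a suitable diffeomorphism.
\end{enumerate}
In {\rm(3)}, smoothness of the minimizer is asserted only for the smooth members.
\end{thm}

\begin{rem}
If $X$ is an analytic submanifold of a Euclidean space, the restrictions of tensors with polynomial coefficients form such a space $\mathcal V$. So Theorem \ref{approx} is a counterpart, for minimizers, of the Nash--Tognoli theorem \cite{N1,T}. By {\rm(3)} and transversality, every regular area-minimizing cone also occurs in an open set of finite dimensional families of metrics. The codimension cannot in general be zero, by \cite{Sm2}.

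Some hypothesis on the singularities is needed. In the examples of \cite{L1} two smooth sheets meet in a Cantor set. In an analytic metric, minimal sheets are analytic and meet in an analytic set.
\end{rem}

\begin{rem}
We do not settle the realization of arbitrary cones with singular links, nor the two strictness conjectures. Theorem \ref{approx} assumes a power rate of convergence to the cones. In multiplicity one this rate holds for integrable cones \cite{AA}. Theorem \ref{real} needs no such assumption.
\end{rem}

The main idea is to multiply the area element by $1+\eps r^\beta$, where $r$ is the distance to $P$ and $\beta$ is a large even integer. This is a small smooth change of the metric, and it splits mass into two terms. The first is minimized by $S$, possibly with no margin. The second behaves like mass in dimension $k+\beta$. For large $\beta$ it admits one of Lawlor's vanishing retractions \cite{Law} with a definite margin, whatever the cone. That margin absorbs every perturbation that vanishes to higher order at $P$. The benefit of high dimension in Lawlor's criterion is well known, see \cite{Law,Z2}. Our treatment of the minimal surface equation follows the usual pattern of \cite{CHS,W,J}.

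In \S\ref{s2} we describe the model cycle, and in \S\ref{s3} we record a density bound. They give a smooth realization in \S\ref{s4}. That step is close to \cite{Z,L2}, and is included because we need uniqueness and both coefficient groups. The weight is built in \S\ref{s5} and used in \S\ref{s6} to show that minimality persists. Theorem \ref{approx} is proved in \S\ref{s7} and Theorem \ref{real} in \S\ref{s8}.

\section{The Model Cycle}\label{s2}

Let $C,X,\alpha$ be as in Theorem \ref{real}, and let $M$ be a connected submanifold representing $\alpha$. Following \cite{Sm,Z}, we use the suspension $\Sigma_C=(C\times\R)\cap S^N$. In charts at its two poles it equals $C$ and $-C$. Take the connected sum of the pairs $(X,M)$ and $(S^N,\Sigma_C)$ at a point of $M$ and a regular point of $\Sigma_C$. The ambient manifold is again $X$.

If $L$ is disconnected, then $N-k\ge2$, because two closed minimal hypersurfaces of a sphere always meet \cite{Fr}. In that case we join the components of the regular part by thin embedded tubes, compatibly with orientations.

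We obtain a multiplicity one cycle $S\in\alpha$ that is smooth and connected away from two points $p_1,p_2$. There are disjoint coordinate balls $B_3(p_i)$ in which $S$ equals $\pm C$. We write $B_\rho$ for the union of the two coordinate balls of radius $\rho$. For $\rho<3$ the manifold $S\setminus\overline B_\rho$ is connected.

We also fix some notation for any $k$-dimensional submanifold $\Sigma$. Points of a normal tube are written $x=\exp_yv$, with $y=\pi(x)\in\Sigma$ and $v$ normal. Put $V=\ker d\pi$. For a unit simple $k$-vector $\xi$ at $x$, the \emph{tilt} $\theta\in[0,1]$ is the length of the component of $\xi$ orthogonal to the line $\Lambda^kV^\perp$. Let $\mathcal G_y$ be the manifold of pairs consisting of a point $x$ with $\pi(x)=y$ and a $k$-plane at $x$.

Suppose that $\Sigma$ is minimal for a metric $g^*$ and that $Z$ is a $g^*$-normal field. Let $\vec\Sigma_y=e_1\wedge\dots\wedge e_k$ span $T_y\Sigma$, and let $\psi_s$ be any variation of $\Sigma$ with velocity $Z$. Then
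\begin{equation}\label{crit}
\frac d{ds}\Big|_{0}\big|e_1\wedge\dots\wedge(e_i+sZ)\wedge\dots\wedge e_k\big|_{g^*}=0,
\qquad
\frac d{ds}\Big|_{0}\big|\psi_{s*}\vec\Sigma_y\big|_{g^*}=0 .
\end{equation}
The second identity is the pointwise first variation formula. With $\psi_s=\exp(sZ)$, the velocities of these two kinds of curves span the tangent space of $\mathcal G_y$ at $(y,T_y\Sigma)$.

\section{Lower Bound of Density}\label{s3}

\begin{lem}\label{dens}
Let $g$ be a smooth metric on a closed manifold and let $D\ge1$. There are $c,\rho_0>0$ with the following property. Let $T$ be a minimizer for a continuous metric $g^*$, let $x\in\spt T$ and let $\rho\le\rho_0$. If $ag\le g^*\le Dag$ on the $g$-ball $B_\rho(x)$ for some constant $a>0$, then
\[
\|T\|_g(B_\rho(x))\ge c\rho^k.
\]
\end{lem}

\begin{proof}
Put $m(s)=\|T\|_g(B_s(x))>0$. For almost every $s$, the slice of $T$ by $\partial B_s(x)$ has mass at most $m'(s)$. By the isoperimetric inequality it bounds a chain in $\overline B_s(x)$ of $g$-mass at most $Km'(s)^{k/(k-1)}$. Minimality gives $m\le KD^{k/2}(m')^{k/(k-1)}$. Hence $(m^{1/k})'$ is bounded below, and we integrate.
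\end{proof}

\section{Realization in a Smooth Metric}\label{s4}

\begin{prop}\label{smooth}
There is a smooth metric $g$ on $X$, Euclidean at $p_1$ and $p_2$ in the charts of \S\ref{s2}, for which the model $S$ is the only minimizer in $\alpha$.
\end{prop}

\begin{proof}
Start with a metric that is Euclidean on $B_3$, and let $H$ be the mean curvature vector of $S$. Multiply the metric by $e^{2f}$, where $f$ vanishes on $S\cup B_2$ and $\nabla^\perp f=H/k$. The resulting metric $g_1$ is Euclidean on $B_2$, and $S$ is minimal for it.

\textbf{Step 1}: minimality in a neighborhood. Let $U_0$ be the union of $B_{1/2}$ and a thin normal tube over $S\setminus\overline B_{1/4}$. Choose smooth functions $\eta,\chi:S\to[0,1]$ with
\[
\eta=0\text{ in }B_{3/4},\quad \eta=1\text{ off }B_1,\qquad \chi=1\text{ in }B_{5/4},\quad\chi=0\text{ off }B_{3/2}.
\]
Let $\Phi$ be the identity on $B_{1/2}$, and put $\Phi(\exp_yv)=\exp_y(\chi(y)v)$ on the tube. Then $\Phi$ is homotopic to the inclusion and $\Phi(U_0)\subset S\cup B_{7/4}$. Let $g_1^V$ be the $V$-part of $g_1$. Put $g_2=g_1$ on $B_{1/2}$ and
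\[
g_2=\big(1+A\eta(y)|v|^2\big)\big(g_1+\eta(y)g_1^V\big)
\]
on the tube. We claim that, for large $A$,
\begin{equation}\label{Phi}
|\Phi_*\xi|_{g_1}\le|\xi|_{g_2}\qquad\text{for all simple $k$-vectors }\xi .
\end{equation}

For $y\in B_{5/4}$ this holds because $\Phi$ is the identity and $g_2\ge g_1$. For the other $y$ we have $\eta=1$, and we consider the smooth function
\[
q=|\Phi_*\xi|_{g_1}^2\big/|\xi|^2_{g_1+g_1^V}
\]
on $\mathcal G_y$. At $v=0$ it satisfies $q\le(1+\theta^2)^{-1}\le1-\theta^2/2$, with equality at $T_yS$. By \eqref{crit}, $(y,T_yS)$ is a critical point of $q$. Here we use that $\Phi\circ\exp(sZ)=\exp(s\chi Z)$, and that $g_1^V$ contributes $O(s^2)$ along this variation.

Transport $\xi$ to $y$ along the normal geodesic, and measure its tilt $\theta$ there. Taylor's formula gives
\[
q\le1-\theta^2/2+K(|v|\theta+|v|^2)\le1+K'|v|^2 .
\]
This proves \eqref{Phi}. After making the tube thinner, we extend $g_2$ to $X$.

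Let $T\in\alpha$ be supported in $U_0$. By the constancy theorem, $\Phi_\#T=dS$ outside $\overline B_{7/4}$ for some $d\in G$. The cycle $\Phi_\#T-dS$ lies in two balls, so $(d-1)\alpha=0$ and $d=1$. Thus $\Phi_\#T$ differs from $S$ by cycles in two Euclidean balls. Since $\pm C$ are area-minimizing,
\begin{equation}\label{loc}
\M_{g_2}(T)\ge\M_{g_1}(\Phi_\#T)\ge\M_{g_1}(S)=\M_{g_2}(S).
\end{equation}

\textbf{Step 2}: from local to global. Let $f\ge0$ be a smooth function with zero set $\spt S$, and put $g=(1+\Lambda f)g_2$. The mass of $S$ does not depend on $\Lambda$. Let $T$ be a minimizer for $g$.

If $\spt T$ has a point outside $U_0$, Lemma \ref{dens} gives $\M_g(T)\ge c\Lambda^{k/2}$ with $c$ independent of $\Lambda$. This is impossible for large $\Lambda$. So \eqref{loc} applies, and it forces $f=0$ on $\spt T$. Then $T=dS$, and $d=1$ as before.
\end{proof}

\section{Construction of a Stabilizing Weight}\label{s5}

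In \S\S\ref{s5}--\ref{s7}, $g$, $S$ and $P$ are as in Theorem \ref{approx}. Put $\Sigma=\spt S\setminus P$. It is a minimal submanifold with finitely many components. Norms and masses refer to $g$ unless another metric is indicated.

Let $r$ be a smooth positive function on $X\setminus P$ that equals $|x|$ in the charts near $P$. For a tensor $f$ on $X\setminus P$ or on $\Sigma$, put
\[
\|f\|_{j;\delta}=\sum_{i\le j}\sup r^{\,i-\delta}|\nabla^if| .
\]
If lengths near a point are divided by the value of $r$ there, the geometry of $(X,g,\Sigma)$ is uniformly bounded. As $r\to0$ it converges smoothly, at the rate $r^\mu$, to that of a regular cone in $\R^N$. All Taylor estimates below are made after this rescaling, so their constants are uniform.

For $x=\exp_yv$ put $t=|v|/r(y)$. Fix a small $\tau\in(0,1)$ such that $\{t<2\tau\}$ is an embedded tube on which $\frac12r(y)\le r(x)\le2r(y)$. Put $\mathcal T=\{t<\tau\}$. Let $\chi(t)$ be a cut-off function equal to one for $t\le\tau$ and supported in $t<2\tau$.

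Let $\phi_s$, $s\ge0$, be the flow on $\Sigma$ of
\[
Y=-\nabla^\Sigma(r^2/2).
\]
On a cone this flow is the contraction by $e^{-s}$.

\begin{lem}\label{weight}
For every sufficiently large even integer $\beta$ there are a constant $c>0$, a smooth function $W$ on $X\setminus P$, a neighborhood $U$ of $\spt S$ and a locally Lipschitz retraction $\Pi:U\to\spt S$ such that:
\begin{enumerate}
\item $W\ge cr^\beta$, and $\|W-r^\beta\|_{j;\beta+\mu}<\infty$ for all $j$;
\item $W=r^\beta$ and $\nabla^\perp W=0$ on $\Sigma$;
\item $\Pi(U\setminus\mathcal T)\subset P$;
\item on $U\cap\mathcal T$ we have $\Pi(x)=\phi_s(y)$ with $s=-2\log(1-t^2/\tau^2)$, and for every unit simple $k$-vector $\xi$ at $x$,
\begin{equation}\label{margin}
r(\Pi x)^\beta\,|\Pi_*\xi|\le W(x)-c\,r(y)^\beta(t^2+\theta^2).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Put $R(x)=r(x)-\chi(t)\,dr_y(v)$. For small $\tau$ we have $R\ge r/2$. On $\Sigma$ we have $R=r$ and $\nabla^\perp R=0$. Since the normal part of $\nabla r$ is $O(r^\mu)$, also $\|R-r\|_{j;1+\mu}<\infty$ for all $j$.

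For an exact cone in $\R^N$ we would have $R(x)=r(y)\sqrt{1+t^2}$ on $\mathcal T$. In general the two sides agree to first order along $\Sigma$, so they differ by $O(r^{1+\mu}t^2)$. Hence we can choose $r_0>0$, independent of $\beta$, such that for $r(y)\le r_0$ and $t\le\tau$,
\begin{equation}\label{r0}
R(x)\ge r(y),\qquad|\nabla^\Sigma r|^2\ge\tfrac12,\qquad\nabla^2_\Sigma(r^2/2)\ge\tfrac12g .
\end{equation}
Let $\eta\ge0$ be a smooth function on $\Sigma$ that is zero for $r\le r_0/2$ and one for $r\ge r_0$. With a constant $A>0$ to be chosen, define
\[
W=R^\beta\big(1+A\eta(y)\chi(t)t^2\big),\qquad U=\{r<r_0/2\}\cup\{t<\tau/2\}.
\]
Then (1) and (2) hold.

Put $\lambda=1-t^2/\tau^2$. Define $\Pi$ on $U\cap\mathcal T$ as in (4), and let it send the rest of the ball around $p_i$ to $p_i$. By \eqref{r0}, for $r(y)\le r_0$ we have
\[
r(\phi_sy)\le e^{-s/2}r(y)=\lambda r(y),\qquad|d\phi_s|\le\lambda .
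\]
Also $|Y|\,|ds|\le K/\lambda$. So $\Pi$ is continuous and has locally bounded derivative on $U$.

It remains to prove \eqref{margin}. Orient $\Sigma$ locally, and put $\omega=r^\beta\mathrm{vol}_\Sigma$ and $w=r(y)^\beta$. The left side of \eqref{margin} is $|\Pi^*\omega(\xi)|$. Write $\phi_s^*\omega=a_s\omega$. Then
\[
\partial_s\log a_s=\big(\operatorname{div}_\Sigma Y-\beta|\nabla^\Sigma r|^2\big)\circ\phi_s .
\]
Therefore $a_s\le e^{Ks}$ everywhere, and $a_s\le e^{-\beta s/2}=\lambda^\beta$ for $r(y)\le r_0$. Moreover
\begin{align*}
\Pi^*\omega&=a_s\big(\pi^*\omega+ds\wedge\pi^*(i_Y\omega)\big)\\
&=a_s\Big[\Big(1+\frac{4t^2|\nabla^\Sigma r|^2}{\lambda\tau^2}\Big)\pi^*\omega+\frac{4t}{\lambda\tau^2r(y)}\,d|v|\wedge\pi^*(i_Y\omega)\Big].
\end{align*}

Let $J$ be the Jacobian of $\pi$ on $V^\perp$. It equals one on $\Sigma$, and by \eqref{crit} its normal derivative vanishes there. So $J\le1+Kt^2$ and
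\[
|\pi^*\omega(\xi)|=wJ\sqrt{1-\theta^2}\le w(1+Kt^2)(1-\theta^2/2).
\]
The form $d|v|$ vanishes on $V^\perp$. Hence the second term in the bracket, evaluated on $\xi$, is at most $Kwt\theta/\lambda$ in absolute value. By Young's inequality,
\begin{equation}\label{jac}
|\Pi^*\omega(\xi)|\le w\,a_s\lambda^{-1}\big(1+K_1t^2-\theta^2/4\big),
\end{equation}
where $K_1$ \emph{does not depend on} $\beta$.

Take $\beta\ge1+\tau^2(K_1+1)$. Then $\lambda^{\beta-1}\le(1+(K_1+1)t^2)^{-1}$. For $r(y)\le r_0$ this gives
\[
|\Pi^*\omega(\xi)|\le w\Big(1-\frac{t^2+\theta^2/4}{1+(K_1+1)t^2}\Big).
\]
Since $W\ge w$ there by \eqref{r0}, we get \eqref{margin}.

At the other points of $U\cap\mathcal T$ we have $t<\tau/2$ and $\eta=1$. There \eqref{jac} gives $|\Pi^*\omega(\xi)|\le w(1+Kt^2-\theta^2/4)$. On the other hand $W\ge w(1-K't^2+c'At^2)$, with $K'$ and $c'>0$ independent of $A$. A large $A$ completes the proof.
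\end{proof}

\section{Persistence of Minimality}\label{s6}

Fix $\beta$ and $W$ as in Lemma \ref{weight}, and put
\[
g_\eps=(1+\eps W)^{2/k}g .
\]
By Lemma \ref{weight}(2), $\Sigma$ is minimal for $g_\eps$. This auxiliary metric need not be smooth at $P$.

\begin{prop}\label{persist}
There are $\eps_0,c_0>0$ with the following property. Let $0<\eps<\eps_0$, and let $\tilde g$ be a $C^2$ metric on $X\setminus P$ such that
\begin{enumerate}
\item $\|\tilde g-g_\eps\|_{2;\beta}\le c_0\eps$,
\item $\Sigma$ is minimal for $\tilde g$, and
\item $\Sigma$ has the same normal spaces for $\tilde g$ as for $g$.
\end{enumerate}
Then $\tilde g$ extends continuously to $X$, and $S$ is the only minimizer in $[S]$ for $\tilde g$.
\end{prop}

\begin{proof}
The extension is clear from (1). Put $\delta=\|\tilde g-g_\eps\|_{2;\beta}$, and define $\sigma$ on $\Sigma$ by
\[
\mathrm{vol}_{\Sigma,\tilde g}=(1+\sigma)\,\mathrm{vol}_{\Sigma,g}.
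\]
Then $\sigma=(\eps+b)r^\beta$ with $\|b\|_{1;0}\le K\delta$. In particular $\sigma>0$ if $c_0$ is small. Put $\sigma=0$ on $P$.

\textbf{Step 1}: a pointwise inequality. We claim that every unit simple $k$-vector $\xi$ at a point $x\in U$ satisfies
\begin{equation}\label{split}
|\xi|_{\tilde g}\ge1+\sigma(\Pi x)\,|\Pi_*\xi| .
\end{equation}
The last term is understood to be zero outside $\mathcal T$.

Write $|\xi|_{\tilde g}=1+\eps W(x)+e(x,\xi)$. Thus $e=(|\xi|_{\tilde g}-|\xi|_{g_\eps})/|\xi|_g$ is a function on the Grassmann bundle, and its rescaled $C^2$ norm is at most $K\delta r^\beta$. Outside $\mathcal T$, \eqref{split} follows from $W\ge cr^\beta$.

Inside $\mathcal T$ put $w=r(y)^\beta$ and $E=t^2+\theta^2$. By (2) and (3), the identities \eqref{crit} hold for all three metrics $g$, $g_\eps$, $\tilde g$ with the same normal fields. So $(y,T_y\Sigma)$ is a critical point of $e$ on $\mathcal G_y$, and the critical value is $b(y)w$. Taylor's formula gives
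\begin{equation}\label{lower}
|\xi|_{\tilde g}-1\ge\eps W(x)+b(y)w-K\delta wE .
\end{equation}

Both $|b|$ and $|Yb|$ are at most $K\delta$, so
\[
|b(\Pi x)-b(y)|\le K\delta\min(s,1)\le K\delta t^2 .
\]
Also $|W(x)-w|\le Kwt^2$ by Lemma \ref{weight}(1),(2). With \eqref{margin} we obtain
\begin{align*}
\sigma(\Pi x)|\Pi_*\xi|&\le\big(\eps+b(y)+K\delta t^2\big)\big(W(x)-cwE\big)\\
&\le\eps W(x)+b(y)w-c\eps wE+K\delta wE .
\end{align*}
Comparison with \eqref{lower} proves \eqref{split} once $c_0$ is small.

\textbf{Step 2}: comparison near $S$. Let $T\in[S]$ be supported in $U$, with $\Pi_\#T=S$ and $T\ne S$. Integrate \eqref{split} over $T$ and use the area formula. Since $S$ is the only minimizer for $g$,
\begin{equation}\label{comp}
\M_{\tilde g}(T)\ge\M_g(T)+\int\sigma\,d\|S\|>\M_g(S)+\int\sigma\,d\|S\|=\M_{\tilde g}(S).
\end{equation}

\textbf{Step 3}: choice of $\eps_0$. Suppose that no $\eps_0$ works. Then there are $\eps_j\to0$, metrics $\tilde g_j$ satisfying (1)--(3), and $\tilde g_j$-minimizers $T_j\ne S$ in $[S]$. The metrics converge uniformly to $g$. By compactness and the uniqueness of $S$, the $T_j$ converge to $S$ in the flat norm. Their masses converge as well, so $\|T_j\|\to\|S\|$.

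By Lemma \ref{dens}, the supports of the $T_j$ eventually lie in a fixed compact subset of $U$. Hence the cycles $\Pi_\#T_j$ have bounded mass and converge to $S$. They are supported in $\spt S$, so they have constant multiplicity on each component of $\Sigma$. Only finitely many such cycles obey a given mass bound. Thus $\Pi_\#T_j=S$ for large $j$, and \eqref{comp} contradicts the minimality of $T_j$.
\end{proof}

\section{Approximation of the Metric}\label{s7}

We now prove Theorem \ref{approx}. Take $\beta\ge\ell$ in Lemma \ref{weight}, and put $m=\beta+4$.

Let $C^{j,1/2}_\delta$ be the weighted H\"older space of normal fields on $\Sigma$ whose rescaled $C^{j,1/2}$ norms are $O(r^\delta)$. We use the following standard fact about the Jacobi operator $\mathcal J$ of a minimal submanifold with conical ends (\cite{LM,MP}; see \cite{Mar} for an account in H\"older spaces).

\begin{thm}[\cite{LM,MP}]\label{fred}
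For $\delta$ outside a discrete subset of $\R$, the map $\mathcal J:C^{j+2,1/2}_\delta\to C^{j,1/2}_{\delta-2}$ is Fredholm. Its image consists of the fields that are $L^2$-orthogonal to a finite dimensional space of smooth normal fields on $\Sigma$.
\end{thm}

Choose $\gamma\in(\beta,\beta+\mu)$ such that Theorem \ref{fred} applies with $\delta=\gamma+1$. Put $\mathcal F=C^{\beta,1/2}_{\gamma-1}$, and let $\mathcal U$ be a closed complement of $\ker\mathcal J$ in $C^{\beta+2,1/2}_{\gamma+1}$.

Let $\mathcal A$ be the Banach space of symmetric $2$-tensors on $X\setminus P$ with norm $\|h\|=\|h\|_{m;\gamma}$. Let $\mathcal B$ be the space of $C^m$ symmetric $2$-tensors on $X$ whose $\beta$-jets vanish at $P$. Since $\gamma<\beta+1$, $\mathcal B$ embeds continuously in $\mathcal A$.

The $\beta$-jet at $P$ is a continuous linear map onto a finite dimensional space, so it is already onto when restricted to $\mathcal V$. Correcting approximations by a linear right inverse with values in $\mathcal V$, we get:
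\begin{equation}\label{jets}
\text{every smooth tensor is a $C^\infty$ limit of elements of $\mathcal V$ with its $\beta$-jet at $P$.}
\end{equation}

\textbf{Step 1}: solving the minimal surface equation. For small $(\eps,h,u)\in\R\times\mathcal A\times\mathcal U$, consider the mean curvature vector of the graph $\{\exp_yu(y)\}$ in the metric $g_\eps+h$. Transport it back to $y$ and take its normal part. Call the result $\mathcal M(\eps,h,u)$. It vanishes exactly when the graph is minimal, and $\mathcal M(\eps,0,0)=0$.

After rescaling, $\mathcal M$ is a smooth function, with uniform bounds, of $\eps$, of the $2$-jet of $u$, and of the $1$-jet of $h$ at $\exp_yu(y)$. Since $h$ has $\beta+4$ derivatives, $\mathcal M$ is a $C^1$ map into $\mathcal F$. Its differential at the origin is
\[
(\dot\eps,\dot h,\dot u)\longmapsto\mathcal J\dot u+\mathcal D\dot h,
\]
where $\mathcal D(fg)=-\frac k2\nabla^\perp f$ whenever $f$ vanishes on $\Sigma$.

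So every smooth compactly supported normal field equals $\mathcal Dh$ for some smooth $h$ supported away from $P$. By Theorem \ref{fred}, finitely many such fields span a complement of the image of $\mathcal J$. Using \eqref{jets}, we may approximate the corresponding tensors by $h_1,\dots,h_q\in\mathcal V\cap\mathcal B$ so that
\[
\mathcal U\times\R^q\to\mathcal F,\qquad(u,a)\mapsto\mathcal Ju+\mathcal D\Big(\sum a_ih_i\Big)
\]
is an isomorphism. The implicit function theorem gives locally unique $C^1$ maps $u(\eps,h)$ and $a(\eps,h)$, defined near the origin, with
\[
\mathcal M\Big(\eps,\,h+\sum a_i(\eps,h)h_i,\,u(\eps,h)\Big)=0 .
\]
By uniqueness both maps vanish at $h=0$. Consequently, for small $a'\in\R^q$,
\begin{equation}\label{ift}
\|u(\eps,h)\|_{\mathcal U}+|a(\eps,h)|\le K\|h\|,\qquad
a\Big(\eps,h+\sum a'_ih_i\Big)=a(\eps,h)-a' .
\end{equation}
The constant $K$ is independent of $\eps$, and so are all constants below.

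\textbf{Step 2}: the solutions minimize. We claim that there is $c_1>0$ such that the following holds for small $\eps>0$.
\begin{quote}
If $\|h\|<c_1\eps$ and $a(\eps,h)=0$, then the only minimizer in $[S]$ for $g_\eps+h$ is $\Psi_\#S$, where $\Psi=\exp Z$ and $\|Z\|_{\beta+2;\gamma+1}\le K\|h\|$.
\end{quote}

Let $Z$ be the parallel extension of $u=u(\eps,h)$ along normal geodesics, multiplied by $\chi(t)$. It obeys the stated bound. So $Z$ extends to a small $C^{\beta+1}$ field on $X$ whose $(\beta+1)$-jet vanishes at $P$, and $\Psi$ is a diffeomorphism isotopic to the identity. Now $\Sigma$ is minimal for $\hat g=\Psi^*(g_\eps+h)$. Writing $\hat g-g_\eps=(\Psi^*g_\eps-g_\eps)+\Psi^*h$, we get
\[
\|\hat g-g_\eps\|_{\beta+1;\gamma}\le K\|h\| .
\]

We still have to align the normal spaces. For a $g$-normal vector $v$, let $Bv$ be the tangent vector for which $v+Bv$ is $\hat g$-normal. Then $\|B\|_{\beta+1;\gamma}\le K\|h\|$. Let $Z'(\exp_yv)$ be $\chi(t)$ times the parallel transport of $Bv$, so that $\|Z'\|_{\beta+1;\gamma+1}\le K\|h\|$.

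The diffeomorphism $\Psi'=\exp Z'$ fixes $\spt S$ pointwise, and $d\Psi'(v)=v+Bv$. Hence $\tilde g=\Psi'^*\hat g$ satisfies (2) and (3) of Proposition \ref{persist}. It also satisfies $\|\tilde g-g_\eps\|_{2;\beta}\le K\|h\|$, which gives (1) if $c_1$ is small. The claim follows from that proposition.

\textbf{Step 3}: choice of the metrics. Let $\zeta$ be a smooth function equal to one on $[0,1]$ and zero on $[2,\infty)$. For small $\rho>0$ put
\[
W_\rho=W+\zeta(r/\rho)(r^\beta-W),\qquad g_{\eps,\rho}=(1+\eps W_\rho)^{2/k}g .
\]
Since $\beta$ is even, $W_\rho$ and $g_{\eps,\rho}$ are smooth on all of $X$. By Lemma \ref{weight}(1),
\[
\|g_{\eps,\rho}-g_\eps\|\le K\eps\rho^{\,\beta+\mu-\gamma}.
\]
As $\gamma<\beta+\mu$, we can fix $\rho$, \emph{independently of} $\eps$, so that the right side is as small a multiple of $\eps$ as we wish.

Take $\eps=\eps_\nu\to0$. By \eqref{jets}, choose $g'_\nu\in\mathcal V$ such that $g'_\nu-g_{\eps,\rho}$ belongs to $\mathcal B$ and has $C^{m+\nu}$ norm at most $\eps^2$. Put
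\[
g_\nu=g'_\nu+\sum a_i(\eps,g'_\nu-g_\eps)\,h_i\in\mathcal V .
\]
By \eqref{ift} and the choice of $\rho$, for large $\nu$ we have
\[
a(\eps,g_\nu-g_\eps)=0,\qquad\|g_\nu-g_\eps\|<c_1\eps .
\]
The tensors $W_\rho g$ and $h_i$ are fixed and the coefficients $a_i$ are $O(\eps)$. So $g_\nu\to g$ in $C^\infty$.

Step 2 now gives the minimizers $\Psi_{\nu\#}S$, with $\Psi_\nu$ converging to the identity in $C^{\beta+1}$. They are smooth away from $P$ by elliptic regularity. The difference $g_\nu-g$ is $O(r^\beta)$, and by enlarging $\beta$ at the outset we may assume $\beta>\ell$. This proves (1) and (2).

Finally, $g_\nu+\mathcal B$ is a closed affine subspace of finite codimension in the space of $C^m$ tensors. By \eqref{ift}, the map $\bar g\mapsto a(\eps,\bar g-g_\eps)$ is a $C^1$ submersion on this subspace near $g_\nu$. Step 2 applies to every metric in its zero set that is close to $g_\nu$. This proves (3). \qed

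\section{Realization in Algebraic Manifolds}\label{s8}

We finish with the proof of Theorem \ref{real}. By Proposition \ref{smooth} and Theorem \ref{approx}, there are a smooth metric $g'$ on $X$ and a $C^1$ submersion $\Theta$ with the following property. It maps a neighborhood of $g'$ in the $C^m$ metrics to some $\R^Q$, it vanishes at $g'$, and every smooth metric in $\Theta^{-1}(0)$ has a unique minimizer $\Psi_\#S$ in $\alpha$.

This minimizer is smooth away from $p_1$ and $p_2$. At these two points the metric is Euclidean and $d\Psi$ is the identity, so the tangent cones are $C$ and $-C$. It remains to find a metric in $\Theta^{-1}(0)$ that is induced by an algebraic embedding.

By \cite{N1,T} we may assume that $X$ is a nonsingular real algebraic subset of some $\R^D$. Let $g_X$ be its induced metric, and fix $\kappa>0$ with $g'-\kappa^2g_X$ positive definite. There is a smooth map $F_0:X\to\R^{D'}$ with
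\[
F_0^*g_E=g'-\kappa^2g_X
\]
that is \emph{free}, meaning that its first and second partial derivatives are everywhere linearly independent. To get it, take a small multiple of the free map $x\mapsto(x_i,x_ix_j)$, and append an isometric embedding for the remaining metric, given by Nash's theorem \cite{N2}.

At a free map, the linearization of $F\mapsto F^*g_E$ is onto the smooth symmetric tensors. Indeed, a tensor $h$ is obtained by solving the linear algebraic system
\[
\dot F\cdot\partial_iF_0=0,\qquad\dot F\cdot\partial_i\partial_jF_0=-h_{ij}/2 .
\]
Hence the $C^1$ map
\[
\widehat\Theta(F)=\Theta(\kappa^2g_X+F^*g_E)
\]
on $C^{m+1}(X,\R^{D'})$ vanishes at $F_0$ and has surjective differential there.

Polynomial maps are dense in $C^{m+1}(X,\R^{D'})$. So there is a $Q$-dimensional space $\mathcal P$ of polynomial maps on which this differential is an isomorphism. Choose a polynomial map $F_1$ close to $F_0$. By the implicit function theorem there is $F_2\in\mathcal P$ with $\widehat\Theta(F_1+F_2)=0$.

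The image of the embedding
\[
x\longmapsto\big(\kappa x,\,F_1(x)+F_2(x)\big)
\]
is the graph of a polynomial map over $\kappa X$. It is therefore a nonsingular real algebraic set, and its induced metric lies in $\Theta^{-1}(0)$. \qed

\begin{thebibliography}{CHS}

\bibitem[AA]{AA} W. K. Allard and F. J. Almgren, Jr., \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981), 215--265.

\bibitem[CHS]{CHS} L. Caffarelli, R. Hardt and L. Simon, \emph{Minimal surfaces with isolated singularities}, Manuscripta Math. 48 (1984), 1--18.

\bibitem[F]{F} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem[FF]{FF} H. Federer and W. H. Fleming, \emph{Normal and integral currents}, Ann. of Math. 72 (1960), 458--520.

\bibitem[Fl]{Fl} W. H. Fleming, \emph{Flat chains over a finite coefficient group}, Trans. Amer. Math. Soc. 121 (1966), 160--186.

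\bibitem[Fr]{Fr} T. Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. 83 (1966), 68--73.

\bibitem[HS]{HS} R. Hardt and L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. 362 (1985), 102--129.

\bibitem[J]{J} D. Joyce, \emph{Special Lagrangian submanifolds with isolated conical singularities. II. Moduli spaces}, Ann. Global Anal. Geom. 25 (2004), 301--352.

\bibitem[Law]{Law} G. Lawlor, \emph{A sufficient criterion for a cone to be area-minimizing}, Mem. Amer. Math. Soc. 91 (1991), no. 446.

\bibitem[L1]{L1} Z. Liu, \emph{On a conjecture of Almgren: area-minimizing submanifolds with fractal singularities}, arXiv:2110.13137.

\bibitem[L2]{L2} Z. Liu, \emph{Area-minimizing submanifolds are not generically smooth, except for geodesics, minimal surfaces, and minimal hypersurfaces}, arXiv:2607.24735.

\bibitem[L3]{L3} Z. Liu, \emph{On Simon's area-minimizing hypersurfaces with fractal singular sets}, arXiv:2609.31615.

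\bibitem[LM]{LM} R. B. Lockhart and R. C. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 12 (1985), 409--447.

\bibitem[Mar]{Mar} S. P. Marshall, \emph{Deformations of special Lagrangian submanifolds}, D.Phil. thesis, Oxford, 2002.

\bibitem[MP]{MP} V. G. Maz'ya and B. A. Plamenevski\u\i, \emph{Estimates in $L_p$ and in H\"older classes and the Miranda--Agmon maximum principle for solutions of elliptic boundary value problems in domains with singular points on the boundary}, Amer. Math. Soc. Transl. (2) 123 (1984), 1--56.

\bibitem[N1]{N1} J. Nash, \emph{Real algebraic manifolds}, Ann. of Math. 56 (1952), 405--421.

\bibitem[N2]{N2} J. Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. 63 (1956), 20--63.

\bibitem[Si]{Si} L. Simon, \emph{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$}, Ann. of Math. 197 (2023), 1205--1234.

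\bibitem[Sm1]{Sm} N. Smale, \emph{Singular homologically area minimizing surfaces of codimension one in Riemannian manifolds}, Invent. Math. 135 (1999), 145--183.

\bibitem[Sm2]{Sm2} N. Smale, \emph{Generic regularity of homologically area minimizing hypersurfaces in eight dimensional manifolds}, Comm. Anal. Geom. 1 (1993), 217--228.

\bibitem[T]{T} A. Tognoli, \emph{Su una congettura di Nash}, Ann. Scuola Norm. Sup. Pisa 27 (1973), 167--185.

\bibitem[W]{W} B. White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. 40 (1991), 161--200.

\bibitem[Z1]{Z} Y. Zhang, \emph{On realization of tangent cones of homologically area-minimizing compact singular submanifolds}, arXiv:1502.03004.

\bibitem[Z2]{Z2} Y. Zhang, \emph{Some configuration results for area-minimizing cones}, arXiv:2510.17240.

\end{thebibliography}

\end{document}
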